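\documentclass{article}
\usepackage{amssymb,amsmath,theorem}

\newcounter{punct}[section]
\renewcommand{\thepunct}{\arabic{section}.\arabic{punct}}
\def\punct{\refstepcounter{punct}{\thepunct. }}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\sm{\smallskip}
\def\ov{\overline}\def\wt{\widetilde}\def\wh{\widehat}
\def\la{\langle}\def\ra{\rangle}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\fra{\mathfrak a}\def\frb{\mathfrak b}\def\frc{\mathfrak c}
\def\frg{\mathfrak g}\def\frh{\mathfrak h}\def\frj{\mathfrak j}
\def\frk{\mathfrak k}\def\frl{\mathfrak l}\def\frn{\mathfrak n}
\def\frp{\mathfrak p}\def\frq{\mathfrak q}\def\frt{\mathfrak t}
\def\fru{\mathfrak u}\def\frz{\mathfrak z}\def\frH{\mathfrak H}
\def\bfG{\mathbf G}\def\bfH{\mathbf H}\def\bfX{\mathbf X}
\def\bfL{\mathbf L}\def\bfN{\mathbf N}
\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cH{\mathcal H}
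\def\cL{\mathcal L}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\OO{\mathrm O}\def\U{\mathrm U}
\def\epsilon{\varepsilon}\def\phi{\varphi}\def\kappa{\varkappa}
\def\le{\leqslant}\def\ge{\geqslant}
\newcommand{\sgn}{\mathop{\mathrm{sign}}\nolimits}
\newcommand{\Ind}{\mathop{\mathrm{Ind}}\nolimits}
\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}

\begin{document}

\begin{center}
\bf\Large
Projectors separating spectra\\
for $L^2$ on reductive symmetric spaces
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small We solve the Gelfand--Gindikin problem on separation of series for
all algebraic reductive symmetric spaces $G/H$, with no restrictions on the rank,
the signature or the root multiplicities. The orthogonal projector onto each series
of $L^2(G/H)$ is written as a finite alternating sum. The summands are built from
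horospherical integrals, explicit differential operators and one-dimensional
Hilbert transforms.}

\section{Formulas for the projectors}

{\bf\punct Problem.} Let $G/H$ be a reductive symmetric space. By the Plancherel
theorem of P.~Delorme \cite{Del} and of E.~P.~van den Ban and H.~Schlichtkrull \cite{BS},
the space $L^2(G/H)$ is a finite orthogonal sum of series: discrete, most continuous
and intermediate. I.~M.~Gelfand and S.~G.~Gindikin \cite{GG} asked for a direct
description of such summands. We take the question in the form used by
Yu.~A.~Neretin \cite{Ner-GL}: {\it to write the projectors onto the series by explicit
formulas}. The Plancherel theorem gives a projector only as an infinite sum over an
orthonormal basis in the discrete spectrum of an auxiliary symmetric space.

\sm

{\bf\punct Known approaches.}
a) Hardy spaces separate the holomorphic discrete series \cite{Ols} and, for certain
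causal spaces, a part of the most continuous series \cite{GKO}.

\sm

b) For the hyperboloids the problem was solved by Gindikin \cite{Gin} and
V.~F.~Molchanov \cite{Mol}; see also \cite{FL}.

\sm

c) Neretin found the projectors for $\U(p,q)$ in \cite{Ner-U} and for
$\GL(n,\C)/\GL(n,\R)$ in \cite{Ner-GL}. He sums spherical distributions, which are
elementary functions in these cases. He observes that this method is not available for
general symmetric spaces, and he doubts whether the general problem is properly
formulated, see \cite{Ner-GL}, Sect.~1, and \cite{Ner-after}.

\sm

d) In Harish-Chandra's theory of cusp forms the series of a group are distinguished by
integrals over unipotent subgroups. On symmetric spaces such integrals behave badly at
infinity. N.~B.~Andersen and M.~Flensted-Jensen \cite{AF} repair their decay on
hyperbolic spaces by an invariant differential operator. Van den Ban and J.~J.~Kuit \cite{BK}
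treat split rank one. Flensted-Jensen and Kuit \cite{FK} treat two spaces of split rank two and
show that the cuspidal integrals diverge for a third one.

\sm

{\bf\punct Purposes of the present work.}
We keep the usual definition of the series and obtain the projectors for all spaces
of Subsect.~\ref{ss:spaces}. The answer is Theorem \ref{th:main}. It contains no
representations, spherical functions or analytic continuation. The integrals in it
converge because of Theorem \ref{th:L2}: an explicit differential operator
makes every horospherical transform square integrable.

\sm

{\bf\punct The spaces.\label{ss:spaces}}
Let $\bfG$ be a connected reductive algebraic group, $\sigma$ an involution of $\bfG$,
and $\bfH$ an open subgroup of $\bfG^\sigma$, all defined over $\R$. Set
$\bfX=\bfG/\bfH$ and denote the base point by $o$. Bold letters stand for complex points
and light letters for real points. The manifold $X$ is a finite disjoint union of
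symmetric spaces of $G$, one of which is $G/H$. The projectors preserve $L^2$ on each of them,
and it is convenient to work with the whole of $X$. The measure $dx$ is the absolute value
of an algebraic volume form that is invariant and defined up to a sign. The involution
attached to a point $x$ is denoted by $\sigma_x$.

Fix a Cartan involution $\theta$ commuting with $\sigma$. Let $K=G^\theta$, and let
$\frg=\frk\oplus\frp=\frh\oplus\frq$ be the decompositions defined by $\theta$ and $\sigma$.
Let $(\cdot,\cdot)$ be a $\sigma$-invariant trace form of a faithful real algebraic
representation; the same symbol denotes the dual form. The bilinear pairing of a test
function and a distribution is $\la\cdot,\cdot\ra$.

\sm

{\bf\punct Horospherical transforms.\label{ss:horo}}
Fix a maximal abelian subspace $\fra_0\subset\frp\cap\frq$ and a Weyl chamber in it. The
parabolic subgroups $Q=L_QN_Q$ defined by vectors of the closed chamber are called
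{\it standard}. Then $\sigma(Q)=L_Q\ov N_Q$ is opposite to $Q$. Let $\fra_Q$ be the
intersection of $\fra_0$ with the center of $\frl_Q$, and let $\rho_Q\in\fra_Q^*$ be the
half-sum of the roots in $\frn_Q$. A vector of $\fra_Q^*$ is {\it dominant} if its products
with these roots are non-negative.

Let $X_Q$ be the set of real points of $\bfL_Q\,o$. It is again a space of our class.
The group
$$
A_Q:=\bigl\{\text{real points of }\exp\fra_{Q,\C}/(\exp\fra_{Q,\C}\cap\bfH)\bigr\}
\simeq(\R^\times)^{\dim\fra_Q}
$$
acts on $X_Q$ and commutes with $L_Q$. The map $(n,y)\mapsto ny$ identifies $N_Q\times X_Q$
with the set $U_Q$ of real points of the open $\mathbf Q$-orbit. This set is dense in $X$.

If $\nu\in\fra_Q^*$ comes from a real character of $\bfL_Q$ inverted by $\sigma$, we put
$h_\nu(nl\,o)=|l^{-\nu}|$ on $U_Q$. The rule $h_{s\nu+s'\nu'}=h_\nu^sh_{\nu'}^{s'}$ defines $h_\nu$ for
all $\nu\in\fra^*_{Q,\C}$. If $\Re\nu$ is dominant, then $|h_\nu|$ is a product of non-negative
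powers of moduli of regular functions, so it is locally bounded on $X$. Set $h_Q:=h_{\rho_Q}$.
Up to a constant, $h_Q^4(x)$ is the modulus of the determinant of the form
$(\cdot,\sigma_x\,\cdot)$ on $\frn_Q$. This determinant vanishes exactly outside the open orbit.
Hence, on a compact subset of $X$, any regular function on the open orbit is $O(h_Q^{-N})$ for some $N$.

We equip $N_Q$, $\ov N_Q$ with the measures given by the Euclidean form $-(\cdot,\theta\,\cdot)$.
An invariant measure $dy$ on $X_Q$ and a Haar measure $d_Qk$ on $K$ are fixed by
\begin{equation}
dx=h_Q(y)^2\,dn\,dy,\qquad \int_KF(k)\,d_Qk=\int_{\ov N_Q}F(\ov n)\,d\ov n,
\label{eq:measures}
\end{equation}
where $F$ is any function with $F(gln)=|\det\mathrm{Ad}(l)|_{\frn_Q}|^{-1}F(g)$.
The {\it horospherical transform} of $f\in C_c^\infty(X)$ is the smooth function
$$
R_Qf(k,y):=h_Q(y)\int_{N_Q}f(kny)\,dn,\qquad k\in K,\quad y\in X_Q.
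$$
The orbits of $N_Q$ are closed, so we integrate over a compact set; cf.~\cite{Kuit}.

If $P\subset Q$ are standard, then $A_Q\subset A_P$, and $P\cap L_Q$ is a standard subgroup for
the space $X_Q$. {\it Objects attached to $P\cap L_Q$ and $X_Q$ in place of $P$ and $X$ get
the superscript $Q$.}

\sm

{\bf\punct Two halves of the differential Vandermonde.\label{ss:V}}
Let $\frb\supset\fra_0$ be a Cartan subspace of $\frq_\C$, let $\frz$ be its centralizer in $\frg_\C$,
and let $\frj\supset\frb$ be a Cartan subalgebra. Denote by $\rho_\frz$ a half-sum of positive
roots of $\frj$ in $\frz$. For $\lambda\in\frb^*$ set
\begin{equation}
V_Q(\lambda):=\prod_{\gamma}\frac{(\lambda+\rho_\frz,\gamma)}{2\pi i},
\label{eq:V}
\end{equation}
where $\gamma$ ranges over the roots of $\frj$ in $\frn_{Q,\C}$. We need two parts of this product:
$$
p_Q(\lambda):=\prod_{\gamma:\,(\rho_\frz,\gamma)<0}\frac{(\lambda+\rho_\frz,\gamma)}{2\pi i},
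\qquad
q_Q(\lambda):=\prod_{\gamma:\,(\rho_\frz,\gamma)\le0}\frac{(\lambda+\rho_\frz,\gamma)}{2\pi i}.
$$
These polynomials are invariant under the Weyl group of $\frb$ in $\frl_{Q,\C}$, see Lemma \ref{l:zeros}.
The Harish-Chandra isomorphism assigns to any invariant polynomial $r$ an invariant differential
operator $r(\partial)$ on $X_Q$; our sign convention is fixed in Subsect.~\ref{ss:waves}.
The transposed operator is $r(-\partial)$.

\sm

{\bf\punct Averaging operators.} Our first result is the following estimate.

\begin{theorem}\label{th:L2}
There is $\epsilon_0>0$ such that for every standard $Q$ and every $f\in C_c^\infty(X)$
\begin{align*}
h_Q^s\cdot p_Q(-\partial)R_Qf&\in L^2(K\times X_Q)\qquad\text{for all $s>0$;}\\
h_Q^s\cdot q_Q(-\partial)R_Qf&\in L^2(K\times X_Q)\qquad\text{for all $s>-\epsilon_0$.}
\end{align*}
\end{theorem}

So for $f_1$, $f_2\in C_c^\infty(X)$ we can define a function on $A_Q$ by the absolutely
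convergent integral
\begin{equation}
\Xi_Q(a):=\int_K\int_{X_Q}\bigl(p_Q(-\partial)R_Qf_1\bigr)(k,ay)\,\,
\ov{\bigl(q_Q(-\partial)R_Qf_2\bigr)(k,y)}\,dy\,d_Qk.
\label{eq:Xi}
\end{equation}
For instance, $\Xi_G(1)=\la f_1,f_2\ra_{L^2(X)}$.

\sm

{\bf\punct Hilbert transforms.\label{ss:hilbert}}
A standard subgroup $P$ is {\it cuspidal} if the {\it rank condition} holds at some $x\in X_P$.
This means that $\sigma_x$ commutes with $\theta$ on $\frl_P$ and that the pair $(\frl_P,\sigma_x)$
has a Cartan subspace $\frt\oplus\fra_P$ with $\frt\subset\frk$. Let $\frz_x$ be the centralizer of
this subspace. Let $\frc$ be a most compact $\theta$-stable Cartan subalgebra of $\frz_x$.
It is also most compact in $\frl_P$.

Let $\beta$ be a real root of $\frc$ in $\frn_P$, and $\check\beta:\R^\times\to L_P$ its coroot.
The condition $\beta^*(t)x=\check\beta(t)x$ defines a homomorphism $\beta^*:\R^\times\to A_P$.
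It is the algebraic cocharacter whose differential is the projection of the coroot to $\fra_P$.
We define two integers.

\sm

--- $r_\beta$ is the half-sum of the numbers $\gamma(\check\beta)$ over the roots $\gamma$ of $\frc$ whose
restrictions to $\frc\cap\frp$ are positive multiples of $\beta$.

\sm

--- $d_\beta$ is the number of quadruples $\{\pm\gamma,\pm\theta\gamma\}$ of roots of $\frc$ in $\frz_x$
such that $\gamma(\check\beta)$ is odd.

\sm

These data do not depend on the choice of $x$, see Subsect.~\ref{ss:indep}.
For a function $\phi$ on $A_P$ set
\begin{equation}
\cH_\beta\phi(a):=\frac1{\pi i}\,\mathrm{p.v.}\!\int_{-\infty}^\infty
\phi\bigl(\beta^*(t)a\bigr)\,\frac{(\sgn t)^{r_\beta+d_\beta+1}}{t(t-1)}\,dt,
\qquad \cH_P:=\prod_\beta\cH_\beta,
\label{eq:H}
\end{equation}
the product being taken over all real roots in $\frn_P$. Thus $\cH_P^Q$ is the product over
the real roots in $\frn_P\cap\frl_Q$.

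Fix a small $\epsilon>0$. Let $\cS_\epsilon(A_P)$ consist of the functions $\phi$ such that
$|a|^{-\epsilon\rho_P}\phi(a)$ is a Schwartz function of $\log|a|\in\fra_P$ on each component of $A_P$.
The operators $\cH_\beta$ preserve this space and commute, see Subsect.~\ref{ss:mellin}.
For $P\subset Q$, restriction maps $\cS_\epsilon(A_P)$ to $\cS_\epsilon(A_Q)$.

\sm

{\bf\punct Formulas for projectors.}
For a cuspidal $P$ denote by $\Pi_P$ the orthogonal projector onto the series of $L^2(X)$ formed by the
representations induced from the discrete series of $X_P$ modulo $\exp\fra_P$.
Two standard subgroups are {\it associated} if their spaces $\fra_P$ are conjugate under the Weyl group
of $\fra_0$. The projector depends only on the class of $P$, and the sum over the classes is the identity.

Let $W_P$ be the group of transformations of $\fra_P$ induced by the Weyl group of $\fra_0$. Let $n_P$ be the
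number of chambers into which the root hyperplanes cut $\fra_P$. For $n_P^Q$ only the roots in $\frl_Q$ are used.

\begin{theorem}\label{th:main}
Let $f_1$, $f_2\in C_c^\infty(X)$. Then $\Xi_Q\in\cS_\epsilon(A_Q)$ for all $Q$, and for each cuspidal $P$
\begin{multline}
\la\Pi_Pf_1,f_2\ra_{L^2(X)}=\frac1{\#W_P}\sum_{j\ge0}\,\,
\sum_{P=Q_0\supsetneq Q_1\supsetneq\dots\supsetneq Q_j}
\frac{(-1)^j}{n_{Q_1}^{Q_0}\cdots n_{Q_j}^{Q_{j-1}}}\times\\ \times
\Bigl(\cH_{Q_0}\cH_{Q_1}^{Q_0}\cdots\cH_{Q_j}^{Q_{j-1}}\,\Xi_{Q_j}\Bigr)(1).
\label{eq:main}
\end{multline}
The sum is taken over the finite set of chains of cuspidal standard subgroups.
\end{theorem}

If $X$ has a discrete series, then $P=G$ gives the projector onto it.

\sm

{\bf\punct Examples.}
a) A complex group has no real roots. So for complex $G$ each projector is a rational linear
combination of the forms $\Xi_Q(1)$. Take $\GL(n,\C)/\GL(n,\R)$. The cuspidal subgroups form a chain
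$P_0\supset P_1\supset\dots$, the Levi factor of $P_k$ is $(\C^\times)^{2k}\times\GL(n-2k,\C)$, and
$n_{P_k}^{P_r}=2^{k-r}(k-r)!$. Summation over chains amounts to inverting the series $e^{z/2}$.
We get a new expression for the projectors of \cite{Ner-GL}:
$$
\la\Pi_{P_r}f_1,f_2\ra_{L^2}=\sum_{k=r}^{[n/2]}\frac{(-1)^{k-r}}{2^k\,r!\,(k-r)!}\,\Xi_{P_k}(1).
$$

b) Let $X$ be the set of nondegenerate real symmetric matrices, that is, the union of the spaces
$\GL(n,\R)/\OO(p,n-p)$. Here spherical distributions are not elementary. The cuspidal subgroups are the block
triangular groups with blocks of size 1 or 2. We have $p_Q=1$, and $q_Q$ is the product of
$(\lambda_i-\lambda_j)/2\pi\sqrt{-1}$ over the pairs $i<j$ lying in different blocks. The group $A_Q$ multiplies
the diagonal blocks by scalars. A pair of blocks of size 1 in positions $i<j$ gives the operator
$$
\cH_{ij}\phi(a)=\frac1{\pi\sqrt{-1}}\,\mathrm{p.v.}\!\int
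\phi(\dots,t^2a_i,\dots,t^{-2}a_j,\dots)\,\frac{dt}{t(t-1)}.
$$
Let $P$ have $r$ blocks of size 2 followed by $n-2r$ blocks of size 1. For $I\subset\{1,\dots,r\}$ let
$P(I)$ be obtained by splitting the blocks with numbers in $I$. Then
$$
\la\Pi_Pf_1,f_2\ra_{L^2}=\sum_I\frac{(-1/2)^{\#I}}{r!\,(n-2r)!}
\Bigl(\prod_{2r<i<j\le n}\cH_{ij}\prod_{i\in I}\cH_{2i-1,2i}\,\,\Xi_{P(I)}\Bigr)(1).
$$

{\bf\punct Remarks.}
The class of Subsect.~\ref{ss:spaces} contains a space for each semisimple symmetric pair of Lie algebras.
We do not treat nonlinear groups, or open subgroups of $G^\sigma$ that are not of the form $\bfH(\R)$.
Neither do we split a series further, for example into holomorphic and non-holomorphic parts.

Functional equations obtained from finite-dimensional representations are a standard tool, see
\cite{VW}, \cite{Ban2}, \cite{CD}. There the shift is along $\fra_P^*$. In Sect.~4 we shift the discrete
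parameter as well, and this locates the poles precisely enough. The Casimir inequality used there is familiar
from translation functors in the weakly fair range \cite{Vog}. The idea of removing bad exponents by an
invariant operator occurs in \cite{AF}, \cite{BK}.

\sm

{\bf\punct Structure of the paper.}
Section 2 proves a differential identity for $N_Q$-invariant eigenfunctions. Section 3 collects the known
results that we use. Theorem \ref{th:L2} is proved in Sect.~4. In Sect.~5 we show that the transcendental
factor of the Plancherel density depends only on a character of $A_P$. Section 6 derives (\ref{eq:main}).

\section{A functional equation for plane waves}

{\bf\punct Zeros of $p_Q$ and $q_Q$.}
Let $\Sigma$ be the root system of $\frb$ in $\frg_\C$, with multiplicities $m_\alpha$.
Let $\Sigma_Q$ be the set of indivisible roots occurring in $\frn_{Q,\C}$. Set
$$
\lambda_\alpha=\frac{(\lambda,\alpha)}{(\alpha,\alpha)},\qquad
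m'_\alpha=\frac{m_\alpha}2+1,\qquad m''_\alpha=\frac{m_\alpha}2+m_{2\alpha}.
$$
Denote by $Z_\alpha$ the list of all numbers $m'_\alpha-2k$ and $m''_\alpha-2k$, where $k=1,2,\dots$,
with repetitions.

\begin{lemma}\label{l:zeros}
Up to nonzero constants,
$$
p_Q(\lambda)=\prod_{\alpha\in\Sigma_Q}\,\prod_{c\in Z_\alpha,\,c>0}(\lambda_\alpha-c),\qquad
q_Q(\lambda)=\prod_{\alpha\in\Sigma_Q}\lambda_\alpha\prod_{c\in Z_\alpha,\,c\ge0}(\lambda_\alpha-c),
$$
and $V_Q(\lambda)=p_Q(\lambda)q_Q(-\lambda)$.
\end{lemma}

{\sc Proof.} Collect the factors of (\ref{eq:V}) for which $\gamma$ restricts to $\alpha$ or $2\alpha$.
They belong to a symmetric pair of rank one. The dual Riemannian algebra of this pair is
$\mathfrak{so}(m+1,1)$, $\mathfrak{su}(n,1)$, $\mathfrak{sp}(n,1)$ or $\mathfrak f_{4(-20)}$.
Substituting $\rho_\frz$ in these four cases, we get the zero $\lambda_\alpha=0$ together with the following zeros:
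$$
\begin{array}{c|l}
(m_\alpha,m_{2\alpha})&\text{values of $\lambda_\alpha$}\\ \hline
(m,0)& m/2-1,\ m/2-2,\ \dots,\ 1-m/2\\
(2n-2,1)& n-2,\ n-4,\ \dots,\ 2-n,\ \text{each twice}\\
(4n-4,3)& \pm1,\pm3,\dots,\pm(2n-3)\ \text{ and }\ \pm1,\pm3,\dots,\pm(2n-1)\\
(8,7)& \pm1,\pm3\ \text{ and }\ \pm1,\pm3,\dots,\pm9
\end{array}
$$
A zero is positive exactly when $(\rho_\frz,\gamma)<0$.\hfill$\square$

\sm

{\bf\punct Plane waves and regular functions.\label{ss:waves}}
Choose a positive system in $\Sigma$, with unipotent group $\bfN_+$ and half-sum $\rho$.
The {\it plane wave} $e_\lambda$ is the holomorphic germ at $o$ given by
$$
e_\lambda(n\exp(Y)\,o)=e^{(\rho-\lambda)(Y)},\qquad n\in\bfN_+,\quad Y\in\frb.
$$
Our convention is $r(\partial)e_\lambda=r(\lambda)e_\lambda$. A function with the same eigenvalues is said
to have {\it parameter} $\lambda$. The same definitions apply to $X_Q$. Let $\square$ and $\square^Q$ be the
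operators on $X$ and $X_Q$ with the symbol $(\lambda,\lambda)$.
For a function $u$ on $X_Q$ we define a function on $U_Q$ by
$$
\wt u(ny):=h_Q(y)^{-1}u(y).
$$
This operation preserves the parameter. Multiplication by $h_\nu$ adds $\nu$ to it.

Let $\cL\subset\frb^*$ be twice the lattice of the characters of $\exp\frb$ that are trivial on $\exp\frb\cap\bfH$.
Real parts in $\frb^*$ are taken with respect to the real span of $\cL$. Let $\eta\in\cL$. By the
Cartan--Helgason theorem, the numbers $\eta_\alpha$ are even, and $\C[\bfX]$ contains exactly one irreducible
submodule $F_\eta$ with the extremal weight $\eta$. Let $\phi_\eta\in F_\eta$ be the vector of this weight with
$\phi_\eta(o)=1$. It generates an irreducible $\bfL_Q$-module $E_\eta$, which restricts injectively to $X_Q$.
For dominant $\eta$ we have $\phi_\eta=e_{\eta+\rho}$.

Define a polynomial in $t$,
$$
S_{\eta,\lambda}(t):=\prod_\zeta\bigl(t-(\lambda+\eta+\zeta,\lambda+\eta+\zeta)\bigr),
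$$
where $\zeta$ ranges over the $\frb$-weights of $F_{-\eta}$ different from $-\eta$. Set
\begin{align}
c_{Q,\eta}(\lambda)&:=\prod_{\alpha\in\Sigma_Q:\,\eta_\alpha>0}
\frac{\prod_{k=1}^{\eta_\alpha/2}(\lambda_\alpha-m'_\alpha+2k)(\lambda_\alpha-m''_\alpha+2k)}
{\prod_{k=1}^{\eta_\alpha}(\lambda_\alpha+k)},
\label{eq:c}\\
b_{Q,\eta}(\lambda)&:=c_{Q,\eta}(\lambda)\,S_{\eta,\lambda}\bigl((\lambda,\lambda)\bigr).\notag
\end{align}

\begin{theorem}\label{th:shift}
Let $\eta\in\cL$. Then $b_{Q,\eta}$ is a polynomial. If $\phi\in E_{-\eta}$ and $u$ is a smooth function on $X_Q$
with parameter $\lambda+\eta$, then on $U_Q$
\begin{equation}
S_{\eta,\lambda}(\square)\,(\phi\,\wt u)=
c_{Q,\eta}(\lambda)\,\bigl(S_{\eta,\lambda}(\square^Q)(\phi u)\bigr)^{\sim},
\label{eq:shift}
\end{equation}
provided the denominator of {\rm(\ref{eq:c})} does not vanish.
\end{theorem}

No dominance condition is imposed on $\eta$.

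\sm

{\bf\punct Proof of Theorem \ref{th:shift}.}
Choose a positive system $\Sigma^+\supset\Sigma_Q$ such that $-\eta$ is dominant for the roots in $\frl_Q$.

\sm

{\it Step 1.} Let $\lambda=\kappa+\rho$, where $\kappa$ and $\kappa+\eta$ are dominant elements of $\cL$.
The highest weights occurring in the product $F_{-\eta}\cdot F_{\kappa+\eta}$ have the form $\kappa+\eta+\zeta$,
where $\zeta$ is a weight of $F_{-\eta}$. So $S_{\eta,\lambda}(\square)$ maps this product into $F_\kappa$.
Comparing weights, we get
\begin{equation}
S_{\eta,\lambda}(\square)(\phi_{-\eta}\,e_{\lambda+\eta})=b(\lambda)\,e_\lambda
\label{eq:b}
\end{equation}
with a scalar $b(\lambda)$. The left-hand side divided by $e_\lambda$ depends polynomially on $\lambda$, and our
set of $\lambda$ is Zariski dense. Hence (\ref{eq:b}) holds for all $\lambda$, and $b$ is a polynomial.

\sm

{\it Step 2.} To find $b$, restrict (\ref{eq:b}) to the noncompact Riemannian real form of $\bfX$ attached to $\frb$.
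There the plane waves are defined globally. Let $\Sigma'$ be the positive system obtained from $\Sigma^+$ by reversing
the roots with $\eta_\alpha>0$. All the reversed roots occur in $\frn_Q$, and $-\eta$ is dominant for $\Sigma'$.
Let $N'$, $e'_\lambda$ correspond to $\Sigma'$. For very antidominant $\lambda$ the Gindikin--Karpelevich formula
(\cite{Hel1}, Ch.~IV, \S6) reads
$$
\int_{N'\cap\ov N_+}e_\lambda(nx)\,dn=\mathrm{const}\cdot
\prod_{\alpha\in\Sigma_Q:\,\eta_\alpha>0}c_\alpha(-\lambda_\alpha)\cdot e'_\lambda(x),
$$
where
$$
c_\alpha(t)=\frac{2^{-t}\,\Gamma(t)}{\Gamma\bigl((t+m'_\alpha)/2\bigr)\,\Gamma\bigl((t+m''_\alpha)/2\bigr)}.
$$
This integration commutes with $\square$. It also commutes with multiplication by $\phi_{-\eta}$, because
$\phi_{-\eta}$ is $N'$-invariant. Moreover, $\phi_{-\eta}e'_{\lambda+\eta}=e'_\lambda$. Integrating (\ref{eq:b}), we obtain
$$
b(\lambda)=S_{\eta,\lambda}\bigl((\lambda,\lambda)\bigr)\prod_{\alpha\in\Sigma_Q:\,\eta_\alpha>0}
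\frac{c_\alpha(-\lambda_\alpha-\eta_\alpha)}{c_\alpha(-\lambda_\alpha)}=b_{Q,\eta}(\lambda).
$$
On $X_Q$ we have $\phi_{-\eta}e^Q_{\lambda+\eta}=e^Q_\lambda$. So (\ref{eq:shift}) holds for
$\phi=\phi_{-\eta}$, $u=e^Q_{\lambda+\eta}$.

\sm

{\it Step 3.} Return to $\lambda=\kappa+\rho$, and let $\wt u$ range over $E_{\kappa+\eta}$. Both sides of
(\ref{eq:shift}) define $\bfL_Q$-homomorphisms $E_{-\eta}\otimes E_{\kappa+\eta}\to E_\kappa$.
For the left-hand side this holds because $E_\kappa$ is the top $\fra_Q$-weight space of $F_\kappa$.
The module $E_\kappa$ is the Cartan component of the tensor product, and by Step 2 the two homomorphisms
agree on the highest vector. So they coincide. By Zariski density, (\ref{eq:shift}) holds for all
$\lambda$, all $\phi\in E_{-\eta}$ and all $u\in\cU(\frl_Q)e^Q_{\lambda+\eta}$.

\sm

{\it Step 4.} After multiplication by $h_Q$, both sides of (\ref{eq:shift}) are algebraic differential expressions in $u$,
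equivariant under $\bfL_Q$. So it suffices to compare them at the points $n\,o$, $n\in\bfN_Q$, for formal
eigenfunctions $u$ at $o$. The space $\cU(\frl_Q)/\cU(\frl_Q)(\frl_Q\cap\frh)$ is a free module over the algebra of
invariant operators \cite{KR}. Let $D_1$, $D_2$, \dots\ be a basis. The difference of the two sides at $n\,o$ is a finite
sum $\sum_jr_j(\lambda)\,D_ju(o)$, where the $r_j$ are rational functions with the denominator of (\ref{eq:c}).
For generic $\lambda$ the functionals $u\mapsto D_ju(o)$ are linearly independent on $\cU(\frl_Q)e^Q_{\lambda+\eta}$.
Indeed, on the Riemannian form the Poisson transform is then bijective on vectors that are finite under the maximal
compact subgroup (\cite{Hel2}, Ch.~III). Hence all $r_j$ vanish.\hfill$\square$

\section{The Plancherel formula}

Apart from Lemma \ref{l:raise}, this section consists of known results.

\sm

{\bf\punct Discrete series.\label{ss:discrete}}
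Let $P$ be standard and $L=L_P$. We have $X_P=\exp\fra_P\times X_P^1$, where $X_P^1$ is given by the equations $h_\nu=1$.
Fix a Haar measure on $\fra_P$. Together with $dy$, it determines a measure on $X_P^1$. A {\it discrete function}
is a $(K\cap L)$-finite joint eigenfunction on $X_P$ that is invariant under $\exp\fra_P$ and square integrable on $X_P^1$.
We need the following facts, due to Flensted-Jensen \cite{FJ} and to T.~Oshima and T.~Matsuki \cite{OM}.
See also \cite{Ban1} for the boundedness in A$^\circ$ and \cite{Vog} for C$^\circ$.

\sm

A$^\circ$. A discrete function vanishes on those components of $X_P$ where the rank condition fails.
It is bounded, and so are all its $\cU(\frl)$-derivatives. Its parameter $\Lambda$ is real, orthogonal to $\fra_P^*$
and regular for the roots in $\frl$. A fixed integer multiple of $\Lambda$ lies in $\cL$.

\sm

B$^\circ$. Let the rank condition hold at $x$. Let $L^d/K^d$ be the Riemannian dual of $L^0/(L^{\sigma_x})^0$, and let
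$H^d\subset L^d$ be the subgroup dual to $K\cap L^0$. Flensted-Jensen's duality preserves Taylor series at the base point. It identifies
$(K\cap L^0)$-finite functions with $H^d$-finite functions of the same types. Let $\Lambda$ be real, regular for $\frl$ and orthogonal to $\fra_P^*$.
Build $e^P_\Lambda$ from the positive system for which $-\Lambda$ is dominant. Then the discrete functions with parameter
$\Lambda$ correspond exactly to the Poisson integrals
\begin{equation}
\int_{K^d}e^P_\Lambda(k^{-1}y)\,v(k)\,dk.
\label{eq:poisson}
\end{equation}
Here $v$ is an $H^d$-finite generalized vector of the principal series, of these types, that is supported on the closed
$H^d$-orbits in the flag manifold.

\sm

C$^\circ$. Let $\Lambda$ be far from the walls. Consider an irreducible module of discrete functions on $L^0x$ with
parameter $\Lambda$. There is a representative $\Lambda\in i\frt^*$ of the parameter with the following properties.
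Let $\frz_{x,\C}+\fru$ be the parabolic subalgebra of $\frl_\C$ defined by $\Lambda$, and $\kappa=\Lambda-\rho(\fru)$.
Then our module is the cohomologically induced module $A_\fru(\kappa)$. The highest vector of its lowest $K$-type has the weight
$\kappa+2\rho(\fru\cap\frp_\C)$, and as a function it does not vanish at $x$.

\begin{lemma}\label{l:raise}
Let $\psi$ be a discrete function with parameter $\Lambda$. Let $\eta\in\cL$ and $\Lambda$ lie in one closed chamber for the
roots in $\frl$. Write $\eta=\eta'+\eta''$, where $\eta'\perp\fra_P^*$ and $\eta''\in\fra_P^*$. Then
$$
\psi=\sum\nolimits_j\phi_j\,\psi_j\,h_{\eta''},
$$
where $\phi_j\in E_{-\eta}$ and the $\psi_j$ are discrete functions with parameter $\Lambda+\eta'$.
\end{lemma}

{\sc Proof.} We work on one component and write $\psi$ in the form (\ref{eq:poisson}). Since $-\eta$ is dominant,
$e^P_\Lambda=\phi_{-\eta}\,e^P_{\Lambda+\eta'}\,h_{\eta''}$. Take a basis $\phi_j$ of $E_{-\eta}$ and expand
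$\phi_{-\eta}(g^{-1}y)=\sum\ell_j(g)\phi_j(y)$. The vectors $\ell_jv$ satisfy the conditions of B$^\circ$ for
$\Lambda+\eta'$. Let $\psi_j$ be their Poisson integrals. They are functions on a finite covering of our component.
Averaging over the covering group does not change $\psi$, $\phi_j$ or $h_{\eta''}$.\hfill$\square$

\sm

{\bf\punct The Plancherel theorem,\label{ss:plancherel}} see \cite{Del}, \cite{BS}.
Let $\psi$ be a discrete function on $X_P$. Denote by $\wt\psi_\nu$ the function $(\psi h_\nu)^\sim$ extended by zero
from $U_P$ to $X$. It has parameter $\Lambda+\nu$. By A$^\circ$ it is locally bounded if $\Re\nu-\rho_P$ is dominant.
It has any prescribed number of continuous derivatives if $\Re\nu$ is dominant enough. As a distribution, $\wt\psi_\nu$
continues meromorphically to all $\nu\in\fra^*_{P,\C}$, see \cite{CD}. The {\it Fourier transform} of $f\in C_c^\infty(X)$ is
$$
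\wh f(k,\psi,\nu):=\bigl\la f(k\,\cdot),\wt\psi_\nu\bigr\ra.
$$
In the domain of convergence it equals $\int_{X_P}R_Pf(k,y)\,\psi(y)h_\nu(y)\,dy$.

Choose an orthonormal basis $\cB_P$ in the discrete part of $L^2(X_P^1)$. We require that each $\psi\in\cB_P$ be a discrete function,
generate an irreducible representation $\pi$ of $L$, and be an eigenvector of $A_P$. Then $\psi h_\nu$ generates a twist $\pi_\nu$ of $\pi$,
and
$$
(\psi h_\nu)(a^{-1}y)=\chi(a)\,(\psi h_\nu)(y),\qquad\chi(a)=\varsigma_\psi(a)\,|a|^\nu,
$$
where $\varsigma_\psi$ is a character of the component group of $A_P$.

Let $\pi$ be any irreducible admissible representation of $L$. The composition of the standard intertwining integrals
$\Ind_P^G\pi_\nu\to\Ind_{\sigma(P)}^G\pi_\nu\to\Ind_P^G\pi_\nu$ is a scalar $\mu_P(\pi_\nu)^{-1}$, meromorphic in $\nu$.
It is unchanged when $\pi_\nu$ is replaced by its contragredient. If $\pi$ is generated by $\psi$, we write $\mu_P(\psi,\nu)$. Set
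$$
B_P(\psi,\nu):=\int_K\wh f_1(k,\psi,\nu)\,\ov{\wh f_2(k,\psi,-\ov\nu)}\,d_Pk.
$$
The Plancherel theorem states that
\begin{equation}
\la\Pi_Pf_1,f_2\ra_{L^2}=\frac1{\#W_P}\sum_{\psi\in\cB_P}\int_{i\fra_P^*}\mu_P(\psi,\nu)\,B_P(\psi,\nu)\,d\nu,
\label{eq:plancherel-P}
\end{equation}
where $d\nu$ is dual to the Haar measure on $\fra_P$. The class of $P$ contains $n_P/\#W_P$ standard subgroups. Therefore
\begin{equation}
\la f_1,f_2\ra_{L^2}=\sum_{P\ \text{cuspidal}}\frac1{n_P}\sum_{\psi\in\cB_P}\int_{i\fra_P^*}\mu_P(\psi,\nu)\,B_P(\psi,\nu)\,d\nu.
\label{eq:plancherel}
\end{equation}

{\sc Remarks.} a) In \cite{Del}, \cite{BS} the theorem is written for normalized Eisenstein integrals and Lebesgue measure.
The normalization consists in applying an inverse intertwining operator, and undoing it produces $\mu_P$.
The constant is $1/\#W_P$ when $dx$ is asymptotic at infinity to the measure on the boundary degeneration
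$G\times_{\sigma(P)}X_P$; see also \cite{DKKS}. Our measures have this property, because the degeneration contains the same open
cell $N_P\times X_P$ with the same measure (\ref{eq:measures}).

b) We apply the theorem to each $G$-orbit in $X$. Let $Q_{\min}$ be the smallest standard subgroup. Since $U_{Q_{\min}}$ is dense,
each orbit contains a point $x\in X_{Q_{\min}}$, and $\sigma_x(Q_{\min})$ is opposite to $Q_{\min}$. Exchanging the roles of $o$ and $x$, we see that
$Q_{\min}$ is minimal with this property. So all orbits have the same standard subgroups. The open $P$-orbits in $X$ correspond to
the $L$-orbits in $X_P$.\hfill$\boxtimes$

\sm

{\bf\punct Harish-Chandra's formula for $\mu$.}
For a character $\omega(t)=|t|^z(\sgn t)^e$ of $\R^\times$ set
\begin{equation}
T(\omega):=-i\tan\frac{\pi(z+e)}2.
\label{eq:T}
\end{equation}
{\it This number does not change when $\omega$ is multiplied by $t^n$, $n\in\Z$.}

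Let $C$ be a Cartan subgroup of $L$, and let $L_C$ be the centralizer of its split part. Let $\delta$ be an irreducible
essentially square integrable representation of $L_C$ with central character $\omega_\delta$. Let $\pi$ be an irreducible subquotient
of a representation of $L$ parabolically induced from $\delta$, and let $\lambda_\pi$ be its infinitesimal character. Then
\begin{equation}
\mu_P(\pi)=\tau(\pi)\prod_\gamma\frac{(\lambda_\pi,\gamma)}{2\pi i},\qquad
\tau(\pi)=\prod_\beta T\bigl((\omega_\delta\circ\check\beta)\cdot\sgn^{r_\beta+1}\bigr).
\label{eq:HC}
\end{equation}
Here $\gamma$ ranges over all roots of $\frc$ in $\frn_P$, $\beta$ ranges over the real ones, and $r_\beta$ is defined as in
Subsect.~\ref{ss:hilbert}. Here and below, identities for $\mu_P$ and $\tau$ are identities of meromorphic functions of the
twist $\nu$. Formula (\ref{eq:HC}) combines the product formula for intertwining operators with Harish-Chandra's evaluation for
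maximal parabolic subgroups, see \cite{HC} and \cite{Kna}, Ch.~XIV. For the constant corresponding to our measures see \cite{Art}, \S3.

\section{Poles and square integrability}

{\bf\punct Poles in the closed chamber.}

\begin{theorem}\label{th:poles}
Let $\psi$ be a discrete function on $X_P$ with parameter $\Lambda$, and let $\Re\nu_0$ be dominant.

{\rm a)} The family $q_P(\Lambda+\nu)\,\wt\psi_\nu$ is holomorphic at $\nu_0$.

{\rm b)} If $Q\supset P$ and $\Re\nu_0=s\rho_Q$ with $s>0$, then $(p_Q\,q_P^Q)(\Lambda+\nu)\,\wt\psi_\nu$ is holomorphic at $\nu_0$.
\end{theorem}

{\sc Proof.} Put $\lambda=\Lambda+\nu$, $\lambda_0=\Lambda+\nu_0$. Take a small $t>0$. In case a) consider the vector
$\Re\lambda_0+t\rho_P$, and in case b) the vector $\Re\lambda_0-t\rho_Q+t^2\rho_P$. Approximate it closely by a rational
vector, and let $\eta\in\cL$ be a large multiple of the latter. Then:

\sm

(i) $\eta$ and $\Re\lambda_0$ lie in one closed chamber of $\Sigma$;

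(ii) $\Re\nu_0+\eta''-\rho_P$ is strictly dominant;

(iii) in case b), $\eta_\alpha<0$ for each $\alpha\in\Sigma_Q$ orthogonal to $\Re\lambda_0$.

\sm

Decompose $\psi$ by Lemma \ref{l:raise}. Apply Theorem \ref{th:shift} to $\phi_j$ and $u=\psi_jh_{\nu+\eta''}$, and sum over $j$.
Since $\psi h_\nu$ has parameter $\lambda$, we get
\begin{equation}
b_{P,\eta}(\lambda)\,\wt\psi_\nu=S_{\eta,\lambda}(\square)\sum\nolimits_j\phi_j\,\wt{(\psi_j)}_{\nu+\eta''}
\label{eq:BS}
\end{equation}
on $U_P$. For very dominant $\Re\nu$ both sides are continuous on $X$. So (\ref{eq:BS}) is an identity of meromorphic families of
distributions on $X$. By (ii) and the boundedness of the $\psi_j$, the right-hand side is holomorphic at $\nu_0$.

It remains to see which factors of $b_{P,\eta}$ vanish at $\lambda_0$. The factors of $S_{\eta,\lambda}((\lambda,\lambda))$ are
\begin{equation}
-2(\lambda,\eta+\zeta)-(\eta+\zeta,\eta+\zeta).
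\label{eq:casimir}
\end{equation}
Here $\eta+\zeta$ is a nonzero sum of roots that are positive for the chamber in (i). So the real part of (\ref{eq:casimir}) is
negative at $\lambda_0$. In (\ref{eq:c}) only roots with $\eta_\alpha>0$ occur, and for them $\Re(\lambda_0)_\alpha\ge0$.
Thus only the factors $\lambda_\alpha-c$ with $c\in Z_\alpha$, $c\ge0$, can vanish. In case b), for $\alpha\in\Sigma_Q$, we even have $c>0$ by (iii).
Now apply Lemma \ref{l:zeros}.\hfill$\square$

\sm

We also need the simplest case of (\ref{eq:BS}). For $\eta\in\cL\cap\fra_P^*$ we have $\phi_{-\eta}h_\eta=1$ on $X_P$, and therefore
\begin{equation}
b_{P,\eta}(\lambda)\,\wt\psi_\nu=S_{\eta,\lambda}(\square)\bigl(\phi_{-\eta}\,\wt\psi_{\nu+\eta}\bigr).
\label{eq:BS-simple}
\end{equation}

{\bf\punct Proof of Theorem \ref{th:L2}.\label{ss:proof-L2}}
Let $Q\ne G$, and let $r$ be $p_Q$ or $q_Q$. Formula (\ref{eq:plancherel}) for the space $X_Q$ gives an isometry
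$\cF$ from $L^2(X_Q)$ into a space $\frH$ of square integrable functions of the quadruples
$$
(P,\psi,\nu,k),\qquad P\subset Q,\quad\psi\in\cB_P,\quad\nu\in i\fra_P^*,\quad k\in K\cap L_Q.
$$
For $s\in\C$ set $\lambda_s=\Lambda+\nu+s\rho_Q$ and
$$
F_f(s):=h_Q^s\cdot r(-\partial)R_Qf(1,\cdot),\qquad
\Phi_f(s):=r(\lambda_s)\,\wh f(k,\psi,\nu+s\rho_Q).
$$
We shall prove that in the required half-plane $F_f(s)\in L^2(X_Q)$ and
\begin{equation}
\cF F_f(s)=\Phi_f(s).
\label{eq:stages}
\end{equation}
Our estimates involve only finitely many derivatives of $f$ and a compact set containing its support. So they are uniform over the
$K$-translates of $f$, and the theorem will follow.

\sm

{\it Step 1. Large $\Re s$.} Let $\phi$ be supported in a fixed compact subset of $X$. On this subset the coordinates of $n$ in the
decomposition $x=ny$ are bounded by a power of $h_Q^{-1}$. The Cauchy--Schwarz inequality gives
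\begin{equation}
\|R_Q\phi(1,\cdot)\|_{L^2(X_Q)}\le\mathrm{const}\cdot\|h_Q^{-N}\phi\|_{L^2(X)}
\label{eq:crude}
\end{equation}
for some $N$. Let $\vartheta$ be a smooth function that equals $0$ near $0$ and $1$ near $+\infty$. Set
$f_{(j)}=\vartheta(jh_Q)h_Q^sf\in C_c^\infty(U_Q)$. Then $r(-\partial+s\rho_Q)R_Qf_{(j)}(1,\cdot)$ belongs to $C_c^\infty(X_Q)$.
Its Fourier transform on $X_Q$ is $r(\lambda_s)\wh{f_{(j)}}(k,\psi,\nu)$. This follows from Fubini's theorem for very dominant $\nu$, and
then by continuation.

Let $j\to\infty$. A differential operator on $X_Q$ can be moved under the sign of $R_Q$, where it has coefficients bounded by a power of
$h_Q^{-1}$. So for large $\Re s$ our functions tend to $F_f(s)$ in $L^2(X_Q)$, by (\ref{eq:crude}).
Next, apply (\ref{eq:BS-simple}) with $\eta$ a multiple of $\rho_P$. It shows that for almost all imaginary $\nu$ the order of $\wt\psi_\nu$ is
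bounded by a number $m$ independent of $\psi$ and $\nu$. For large $\Re s$ we have $f_{(j)}\to h_Q^sf$ in $C^m$, and
$h_Q^s\wt\psi_\nu=\wt\psi_{\nu+s\rho_Q}$. Thus (\ref{eq:stages}) holds in some half-plane $\Re s>s_0$.

The polynomials invariant under the Weyl group of $\Sigma$ define a finite map. So any polynomial in $\lambda$ is majorized by
a finite sum $\sum|I_l(\lambda)|$, where the $I_l$ are invariant. Also
\begin{equation}
I_l(\lambda_s)\,\Phi_f(s)=\Phi_{I_l(-\partial)f}(s).
\label{eq:majorize}
\end{equation}
Hence, for $\Re s>s_0$, the product of $\Phi_f(s)$ with any polynomial in $\lambda_s$ is locally bounded in $\frH$.

\sm

{\it Step 2. Absence of poles.} Take $\eta=M\rho_Q\in\cL$ with $M>|s_0|+2$. The function $\phi_{-\eta}$ is $(K\cap L_Q)$-invariant.
So (\ref{eq:BS-simple}) gives a finite relation
\begin{equation}
b(\lambda_s)\,\Phi_f(s)=\sum\nolimits_lw_l(\lambda_s)\,\Phi_{\phi_{-\eta}\square^lf}(s+M),
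\label{eq:difference}
\end{equation}
where the $w_l$ are polynomials and $b(\lambda)=b_{P,\eta}(\lambda)\,r(\lambda+\eta)$.
Up to a constant, $b$ is a product of rational affine functions. None of them is constant in the direction $\rho_Q$.
For (\ref{eq:casimir}) this follows from $(\eta,\eta+\zeta)>0$. Thus $b(\lambda_s)$ is a polynomial in $s$ whose degree and leading
coefficient do not depend on $\psi$, $\nu$. By A$^\circ$, the real parts of its zeros lie in a fixed lattice $\epsilon_0\Z$,
where we can assume $0<\epsilon_0<1$.

The number $q_P^Q(\lambda_s)$ does not depend on $s$ and is nonzero for almost all $\nu$. For such $\nu$, Theorem \ref{th:poles} shows that
$\Phi_f(s)$ has no poles in $\Re s>0$ if $r=p_Q$, and no poles in $\Re s\ge0$ if $r=q_Q$. In the second case (\ref{eq:difference})
excludes poles in $-\epsilon_0<\Re s<0$ as well.

\sm

{\it Step 3. Bounds.} We use Malgrange's inequality. If $b$ is a monic polynomial of degree $d$ and $\Phi$ is holomorphic in the disk
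$|s'-s|\le t$, then
\begin{equation}
|\Phi(s)|^2\le\frac{t^{-2d}}{2\pi}\int_0^{2\pi}\bigl|(b\Phi)(s+te^{i\phi})\bigr|^2\,d\phi.
\label{eq:malgrange}
\end{equation}
(To see this, replace $b$ by the reciprocal polynomial, which has the same modulus on the circle.)
Apply it for each quadruple, substitute (\ref{eq:difference}), and integrate over the quadruples. By Step 1, $\|\Phi_f(s)\|_\frH$ is locally
bounded in the half-plane found in Step 2. So $\Phi_f$ is a holomorphic $\frH$-valued function there. Its values lie in the closed
subspace $\cF L^2(X_Q)$ for $\Re s>s_0$, and hence in the whole half-plane. Finally, $\cF^{-1}\Phi_f(s)$ and $F_f(s)$ are holomorphic families of
distributions on $X_Q$ that agree for large $\Re s$. So they agree in the whole half-plane.\hfill$\square$

\section{The Plancherel density}

{\bf\punct Statement.} For a cuspidal $P$ and a character $\chi$ of $A_P$ set
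\begin{equation}
\tau_P(\chi):=\prod_\beta T\bigl((\chi\circ\beta^*)\cdot\sgn^{r_\beta+d_\beta+1}\bigr),
\label{eq:tau}
\end{equation}
with the same roots $\beta$ as in (\ref{eq:H}).

\begin{theorem}\label{th:mu}
Let $\psi\in\cB_P$ have parameter $\Lambda$, and let $\chi=\varsigma_\psi|\cdot|^\nu$. Then
$$
\mu_P(\psi,\nu)=V_P(\Lambda+\nu)\,\tau_P(\chi).
$$
\end{theorem}

The representation $\pi_\nu$ has the infinitesimal character $\Lambda+\nu+\rho_\frz$. So by (\ref{eq:HC}) we must show that
$\tau(\pi_\nu)=\tau_P(\chi)$. In general $\pi$ is not tempered, and we cannot apply (\ref{eq:HC}) directly to the Cartan subalgebra of
Subsect.~\ref{ss:hilbert}.

\sm

{\bf\punct Independence of the base point.\label{ss:indep}}
The most compact Cartan subalgebras of $\frl$ are conjugate under $L$. So it suffices to compare two points $x_1$, $x_2$ leading to the same $\frc$.
Clearly, $\beta^*$ and $r_\beta$ are the same for both. The two Cartan subspaces $\frb_1$, $\frb_2\subset\frc_\C$ satisfy
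$\frb_2=w\frb_1$ for some $w$ in the Weyl group of $\frl_\C$. Let $d(\beta,\frb_j)$ be the number of roots $\gamma$ that vanish on $\frb_j$ and have
odd $\gamma(\check\beta)$. Then $d(\beta,\frb_2)=d(w^{-1}\beta,\frb_1)$.

The projection of the real root $\beta$ to each $\frb_j^*$ is its projection to $\fra_P^*$, and this vector is fixed by $w$. So $\beta$ and $w^{-1}\beta$ have the
same length and the same restriction to $\frb_1$. In each of the four rank one cases of Lemma \ref{l:zeros}, two such roots are conjugate under
the group generated by $-\sigma_{x_1}$ and the Weyl group of $\frz_{x_1,\C}$. This group preserves $d(\cdot,\frb_1)$.
Hence $d_\beta$ is the same for $x_1$ and $x_2$.

\sm

{\bf\punct Tensor products.}

\begin{lemma}\label{l:tensor}
Let $F$ be a finite-dimensional algebraic representation of $\bfL$. Let $\pi$, $\pi'$ be irreducible admissible representations of $L$, and let
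$\pi$ be a subquotient of $\pi'\otimes F$. Then $\tau(\pi_\nu)=\tau(\pi'_\nu)$.
\end{lemma}

{\sc Proof.} By the subquotient theorem, $\pi'$ occurs in a representation induced from a finite-dimensional irreducible representation $\delta'$ of a
minimal parabolic subgroup of $L$. Then $\pi$ occurs in the representation induced from an irreducible constituent $\delta$ of $\delta'\otimes F$.
On the maximal split torus, $\omega_\delta/\omega_{\delta'}$ is a weight of $F$. So its composition with a real coroot has the form $t^n$.
Now apply (\ref{eq:T}) and (\ref{eq:HC}).\hfill$\square$

\sm

{\bf\punct Proof of Theorem \ref{th:mu}.}
{\it Step 1. Reduction to large $\Lambda$.} In Lemma \ref{l:raise} take $\eta$ orthogonal to $\fra_P^*$ and deep in the chamber of $\Lambda$.
Then $A_P$ acts trivially on $E_{-\eta}$, so we can assume that all $\psi_j$ transform under $A_P$ by $\varsigma_\psi$. It follows that $\pi$ is a subquotient
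of $\pi'\otimes E_{-\eta}$, where $\pi'$ is an irreducible module of discrete functions with parameter $\Lambda+\eta$ and the same character $\varsigma_\psi$.
By Lemma \ref{l:tensor} we can replace $\pi$ by $\pi'$.

So we can assume that C$^\circ$ applies. Restrict the functions of $\pi$ to a component $L^0x$ on which they are not all zero. We find an
$L^0$-submodule $A_\fru(\kappa)\subset\pi$ and a vector $\psi_0$ in it such that $\psi_0$ has the weight $\kappa+2\rho(\fru\cap\frp_\C)$ and $\psi_0(x)\ne0$.

\sm

{\it Step 2. Reduction to the most compact Cartan subgroup.} Let $C$ be the Cartan subgroup attached to $x$ in Subsect.~\ref{ss:hilbert}.
Choose a $\theta$-stable positive system for $\frc$ in $\frl$ that contains the roots of $\fru$. Let $\rho_\frl$ be its half-sum, and $\rho_{\mathrm{im}}$ the
half-sum of its imaginary roots. Let $\zeta$ be congruent to $\kappa$ modulo the root lattice. Denote by $\Theta(\zeta)$ the Euler characteristic of
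the cohomological induction of $\zeta$ from our Borel subalgebra. It is a virtual character of $L^0$ with the infinitesimal character $\zeta+\rho_\frl$.
We use three standard facts, see \cite{KV}, Chs.~V, VII, XI.

\sm

--- A nonzero multiple of $A_\fru(\kappa)$ is an integer combination of the $\Theta(\zeta)$. This is obtained by inducing the
Bernstein--Gelfand--Gelfand resolution of a one-dimensional $\frz_x$-module. Up to a sign, the multiple is the Euler characteristic of the flag
manifold of $\frz_x\cap\frk$.

\sm

--- Multiplication by a finite-dimensional virtual character $\sum e^{\zeta_j}$ takes $\Theta(\zeta)$ to $\sum\Theta(\zeta+\zeta_j)$.

\sm

--- For very dominant $\zeta$, the character $\pm\Theta(\zeta)$ is parabolically induced from an essentially square integrable representation of
$L_C\cap L^0$ with the Harish-Chandra parameter $\zeta+\rho_\frl$.

\sm

Given $\zeta$, take a very dominant $\zeta_0$ in the root lattice, and multiply $\Theta(\zeta+\zeta_0)$ by the Weyl group orbit sum $\sum_we^{-w\zeta_0}$.
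Among the summands $\Theta(\zeta+\zeta_0-w\zeta_0)$, only $\Theta(\zeta)$ has the infinitesimal character $\zeta+\rho_\frl$. So each constituent of $\Theta(\zeta)$
occurs in a tensor product of $\pm\Theta(\zeta+\zeta_0)$ with a representation $F$ of the adjoint group. In particular, this applies to $A_\fru(\kappa)$.

Now induce from $L^0$ to $L$. We see that $\pi$ is a subquotient of $(\Ind\delta)\otimes F$. Here $\delta$ is an irreducible essentially square
integrable representation of $L_C$ with the Harish-Chandra parameter $\kappa+\zeta_1+\rho_\frl$, and $\zeta_1$ lies in the root lattice. On the center $Z(L)$, the
character $\omega_\delta$ equals the central character $\omega_\pi$ of $\pi$. By Lemma \ref{l:tensor}, $\tau(\pi)$ is given by (\ref{eq:HC}) with this $\delta$.

\sm

{\it Step 3. The sign.} The term $\zeta_1$ multiplies $\omega_\delta\circ\check\beta$ by an integer power of $t$. This does not affect $T$, so we omit $\zeta_1$.
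The weights $\kappa$, $\rho_\frl$ vanish on $\frc\cap\frp$. Hence, after the twist by $\nu$, the characters $\omega_\delta\circ\check\beta$ and
$\chi\circ\beta^*$ agree for $t>0$. It remains to compare them at $t=-1$.

The involution $\theta$ permutes the simple roots of $\frl$. So the torus corresponding to $C$ in the adjoint group of $\bfL$ has a connected group of real
points: it is a product of circles and groups $\C^\times$. Therefore $C=Z(L)\,C^0$, and
$$
\check\beta(-1)=zc,\qquad z\in Z(L),\quad c\in C^0\cap K.
$$
The element $c$ is central in $L_C$. The formula for the central character of a discrete series gives
$$
\omega_\delta\bigl(\check\beta(-1)\bigr)=\omega_\pi(z)\,c^{\,\kappa+\rho_\frl-\rho_{\mathrm{im}}}.
$$
On the other hand, $\beta^*(-1)x=\check\beta(-1)x$. Evaluating $\psi_0$ at this point and dividing by $\psi_0(x)$, we get
$$
\chi\bigl(\beta^*(-1)\bigr)=\omega_\pi(z)\,c^{\,\kappa+2\rho(\fru\cap\frp_\C)}.
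$$
On $\frc\cap\frk$, the weight $\rho_\frl-\rho_{\mathrm{im}}$ is the sum of representatives of all pairs $\{\gamma,\theta\gamma\}$ of positive complex roots.
The weight $2\rho(\fru\cap\frp_\C)$ is the same sum over the pairs lying in $\fru$, plus some imaginary roots. For each root $\gamma$ of $\frl$ we have
$c^\gamma=(-1)^{\gamma(\check\beta)}$, and this is 1 for imaginary $\gamma$. So the ratio of our two expressions is the product of
$(-1)^{\gamma(\check\beta)}$ over the positive complex pairs in $\frz_x$. It equals $(-1)^{d_\beta}$. Thus (\ref{eq:HC}) turns into (\ref{eq:tau}).\hfill$\square$

\section{Calculations}

{\bf\punct The Mellin transform of the Hilbert kernel.\label{ss:mellin}}
For $0<\Re z<1$ we have
$$
\mathrm{p.v.}\!\int_0^\infty\frac{t^{z-1}dt}{t-1}=-\pi\cot\pi z,\qquad
\int_0^\infty\frac{t^{z-1}dt}{t+1}=\frac\pi{\sin\pi z}.
$$
Hence for $\omega(t)=|t|^z(\sgn t)^e$
$$
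\frac1{\pi i}\,\mathrm{p.v.}\!\int_{-\infty}^\infty\frac{\omega(t)\,dt}{t(t-1)}
=\frac{(-1)^e-\cos\pi z}{i\sin\pi z}=T(\omega).
$$
The elements of $\cS_\epsilon(A_P)$ are the integrals of characters $\chi=\varsigma|\cdot|^\nu$ over $\Re\nu=\epsilon\rho_P$ with Schwartz densities.
For small $\epsilon$, all the characters $\chi\circ\beta^*$ have $0<\Re z<1$. On such a line $T$ is bounded together with its derivatives.
So $\cH_P$ and $\cH_P^Q$ preserve $\cS_\epsilon(A_P)$, and they multiply the density by $\tau_P(\chi)$ and $\tau_P^Q(\chi)$ respectively.

\sm

{\bf\punct The discrete parts of the functions $\Xi$.}
For a cuspidal $P$ and $\chi=\varsigma|\cdot|^\nu$ set
$$
\xi_P(\chi):=\sum_{\psi\in\cB_P:\ \varsigma_\psi=\varsigma}V_P(\Lambda+\nu)\,B_P(\psi,\nu),
\qquad\ell(\nu):=\prod_\gamma(\nu,\gamma),
$$
where $\gamma$ ranges over the roots of $\frj$ in $\frn_{P,\C}$.

\begin{lemma}\label{l:tube}
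In some tube $|\Re\nu|<\epsilon_1$ the function $\ell(\nu)\,\xi_P(\chi)$ is holomorphic and rapidly decreasing.
\end{lemma}

{\sc Proof.} For dominant $\nu$ the function $h_\nu$ is bounded on the support of $R_Pf$. So by Theorem \ref{th:L2},
$h_\nu\,q_P(-\partial)R_Pf$ is square integrable whenever $\Re\nu+\frac12\epsilon_0\rho_P$ is dominant. In the interior of this domain, its integral over
$\exp\fra_P$ converges and is a holomorphic function of $\nu$ with values in $L^2(K\times X_P^1)$. This function is bounded in a tube around $i\fra_P^*$.
Its coefficients with respect to $\cB_P$ are $q_P(\Lambda+\nu)\wh f(k,\psi,\nu)$. By Bessel's inequality, they form a bounded holomorphic function with values
in $L^2(K\times\cB_P)$. It decreases rapidly by the argument of (\ref{eq:majorize}).

Next, for any $Q\supset P$ we have
\begin{equation}
p_Q(\Lambda+\nu)\,\ov{q_Q(\Lambda-\ov\nu)}=V_Q(\Lambda+\nu).
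\label{eq:pq}
\end{equation}
Indeed, the substitution $\gamma\mapsto-\sigma\gamma$ shows that $\ov{q_Q(\Lambda-\ov\nu)}$ is the value of $V_Q/p_Q$ at $-\Lambda+\nu$.
The map $\Lambda+\nu\mapsto-\Lambda+\nu$ is the action of $-\theta$ on the dual of the Cartan subspace $\frt\oplus\fra_P$. It permutes $\Sigma_Q$ and preserves
multiplicities. By Lemma \ref{l:zeros} it preserves $V_Q/p_Q$.

Thus $\ell\,\xi_P$ is the inner product of the above vector-valued functions for $f_1$ at $\nu$ and for $f_2$ at $-\ov\nu$, taken with the weight
$\ell(\nu)\,(p_P/q_P)(\Lambda+\nu)$. Up to a polynomial in $\nu$, this weight is a product of fractions $(\nu,\gamma)/(\Lambda+\nu,\gamma)$.
The numbers $(\Lambda,\gamma)$ lie in a fixed lattice. So in a narrow tube these fractions are holomorphic and bounded uniformly in $\Lambda$.\hfill$\square$

\sm

We write $\int_{(\nu_0)}d\chi$ for the summation over $\varsigma$ and the integration over $\nu\in\nu_0+i\fra_P^*$. By the lemma, the function
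$$
\Xi_P^\circ(a):=\int_{(\epsilon\rho_P)}\chi(a)\,\xi_P(\chi)\,d\chi
$$
belongs to $\cS_\epsilon(A_P)$.

\sm

{\bf\punct A triangular system.}

\begin{lemma}\label{l:system}
For each standard $Q$ we have, on $A_Q$,
\begin{equation}
\Xi_Q=\sum_{P\subset Q,\ P\ \text{\rm cuspidal}}\frac1{n_P^Q}\,\cH_P^Q\,\Xi_P^\circ.
\label{eq:system}
\end{equation}
For each cuspidal $P$,
\begin{equation}
\la\Pi_Pf_1,f_2\ra_{L^2}=\frac1{\#W_P}\bigl(\cH_P\,\Xi_P^\circ\bigr)(1).
\label{eq:Pi-circ}
\end{equation}
\end{lemma}

{\sc Proof.} In (\ref{eq:Xi}) multiply the first factor by $h_Q^\epsilon$ and the second by $h_Q^{-\epsilon}$. Both become square integrable.
Apply the Plancherel formula for $X_Q$ and use (\ref{eq:stages}) and (\ref{eq:pq}). Since $\ov N_P=\ov N_Q(\ov N_P\cap L_Q)$, the integrations over $K$ and
$K\cap L_Q$ combine into $d_Pk$. We obtain the absolutely convergent expression
$$
\Xi_Q(a)=\sum_{P\subset Q}\frac1{n_P^Q}\sum_{\psi\in\cB_P}\,\int_{\epsilon\rho_Q+i\fra_P^*}
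\chi(a)\,\mu_P^Q(\psi,\nu)\,V_Q(\Lambda+\nu)\,B_P(\psi,\nu)\,d\nu.
$$
Here we used that $\mu_P^Q$ is invariant under shifts of $\nu$ along $\fra_Q^*$. Theorem \ref{th:mu} for the space $X_Q$ gives
$\mu_P^Q=V_P^Q\,\tau_P^Q$, and $V_P^QV_Q=V_P$. The factor $\tau_P^Q$ depends on $\psi$ only through $\varsigma_\psi$. Therefore
\begin{equation}
\Xi_Q(a)=\sum_{P\subset Q}\frac1{n_P^Q}\int_{(\epsilon\rho_Q)}\chi(a)\,\tau_P^Q(\chi)\,\xi_P(\chi)\,d\chi.
\label{eq:before-shift}
\end{equation}

We move the contour from $\epsilon\rho_Q$ to $\epsilon\rho_P$. By Lemma \ref{l:tube} and (\ref{eq:tau}), in a narrow tube the function $\tau_P^Q\xi_P$
can have poles only along the hyperplanes $(\nu,\gamma)=0$, where $\gamma$ occurs in $\frn_P$. There are two cases.

\sm

--- Let $\gamma$ occur in $\frl_Q$. Then the hyperplane meets the initial contour in real codimension one. The integrand is integrable on this contour,
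so it has no pole along the hyperplane.

\sm

--- Let $\gamma$ occur in $\frn_Q$. Then $(\cdot,\gamma)$ is positive on the segment joining $\epsilon\rho_Q$ and $\epsilon\rho_P$, so we do not meet the hyperplane.

\sm

Cancellation of linear factors preserves rapid decrease, by (\ref{eq:malgrange}). So the contour can be moved. By Subsect.~\ref{ss:mellin}, the integral in
(\ref{eq:before-shift}) becomes $\cH_P^Q\Xi_P^\circ(a)$. This proves (\ref{eq:system}). The same argument with $Q=G$, applied to (\ref{eq:plancherel-P}),
proves (\ref{eq:Pi-circ}).\hfill$\square$

\sm

{\bf\punct Proof of Theorem \ref{th:main}.}
By (\ref{eq:system}), $\Xi_Q\in\cS_\epsilon(A_Q)$. Let $Q$ be cuspidal. Since $n_Q^Q=1$ and $\cH_Q^Q$ is the identity, we can rewrite (\ref{eq:system}) as
$$
\Xi_Q^\circ=\Xi_Q-\sum_{Q'\subsetneq Q}\frac1{n_{Q'}^Q}\,\cH_{Q'}^Q\,\Xi_{Q'}^\circ,
$$
where $Q'$ ranges over cuspidal subgroups. We start with $Q=P$ and substitute this relation into itself. After finitely many steps all functions $\Xi^\circ$
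disappear from the right-hand side, and each chain $P=Q_0\supsetneq\dots\supsetneq Q_j$ has contributed one term. Substituting the result into
(\ref{eq:Pi-circ}), we get (\ref{eq:main}).\hfill$\square$

\end{document}
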